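\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\SL}{{\rm SL}(2,\RR)}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Rel}{{\rm Rel}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Spectral gaps of Hurwitz spaces]{Uniform spectral gaps and expansion\\ for Hurwitz spaces of torus coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Selberg's spectral gap theorem for Hurwitz spaces of torus coverings. Fix an arbitrary ramification profile of genus at least three with at least two branch points. Outside a fixed exceptional subvariety, the components of the spaces of primitive coverings have a spectral gap independent of the degree. Their number is bounded, and the corresponding graphs of Hurwitz tuples are expanders.

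In Part~I we study the foliation of a stratum obtained by moving one group of zeros against the others. On every non-hyperelliptic component, a generic leaf is determined by its periods and a level structure. In Part~II we show that almost invariant functions for $\SL$ are almost constant on these leaves. This transfers the problem to a homogeneous space, where property~(T) applies.
\end{abstract}

\maketitle

\part*{Introduction}

The Hurwitz spaces $H_d(\Pi)$ of degree~$d$ torus coverings with ramification profile~$\Pi$ are the finite models through which Masur--Veech volumes and Siegel--Veech constants are computed (\cite{EO}, \cite{CMZ}). The quasimodular forms in these computations are sums over all coverings, and do not see how the coverings are linked by monodromy. Chen, M\"oller and Zagier point out in \cite[Section~2.1]{CMZ} that even the components of $H_d(\Pi)$ are hard to determine. Nor do these sums say how quickly the counting functions of a flat surface approach their asymptotics.

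Both questions are governed by the spectrum of the $\SL$-action. We say that a probability preserving action has \emph{gap}~$\varepsilon$ if
\[
\sup_{\|h\|\le2}\|hf-f\|_2\;\ge\;\varepsilon\,\|f\|_2\qquad\text{for all $f\in L^2$ of mean zero.}
\]
Every orbit closure has some gap (\cite{AGY}, \cite{AG}). The gap is uniform for congruence covers of the modular curve by Selberg (\cite{Se}), and for congruence covers of a fixed stratum by Magee (\cite{Ma}). Hurwitz spaces, however, are defined by permutations rather than congruences. For square-tiled surfaces in $\Omega\mathcal M_2(2)$, uniformity in the degree was conjectured by McMullen (see \cite{JM}).

A covering is \emph{primitive} if it does not factor through a non-trivial isogeny. Every covering factors uniquely as a primitive one followed by an isogeny. Our main result (Theorem~\ref{thm:hurwitz} and Corollary~\ref{cor:expander}) is the following.
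\begin{itemize}
\item[$\bullet$] Let $\Pi$ be any ramification profile with $n\ge2$ branch points and genus $g\ge3$. There are $\varepsilon>0$ and an exceptional subset~$Z$ of the stratum such that, for every~$d$, every component of primitive coverings in $H_d(\Pi)$ not contained in~$Z$ has gap~$\varepsilon$. The number of these components is bounded independently of~$d$.
\item[$\bullet$] The orbits of Hurwitz tuples corresponding to these components form a family of expander graphs. Any two tuples in such an orbit are related by $O(\log d)$ elementary moves.
\end{itemize}
Here $Z$ consists of the hyperelliptic component, if there is one, and finitely many orbit closures of positive codimension. It does not depend on~$d$. Coverings of degree at most~$D$ equidistribute in the stratum as $D\to\infty$ (\cite{EO}, \cite[Section~17]{CMZ}), so the theorem applies to almost all primitive coverings in each non-hyperelliptic component. The gap controls the error term in \cite{NRW}. Hence the number of cylinders of length at most~$T$ on almost every surface in these Hurwitz spaces is $\pi c_{\rm cyl}T^2+O(T^{2-\kappa})$, with $\kappa>0$ independent of~$d$.

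The constants depend on $\Pi$ and are not effective. We do not treat a single branch point, and so we do not prove McMullen's conjecture. Removing $Z$ would be at least as hard. Indeed, the double covers of a square-tiled surface in a minimal stratum, branched over its zero and a moving point, form a Hurwitz space with two branch points that has the Teichm\"uller curve as a factor.

\medskip
\noindent{\bf Part I: Moving a group of zeros.}
Moving one branch point translates all zeros above it simultaneously. This motion makes sense on the whole stratum and defines a foliation with leaves of complex dimension one. In Theorem~\ref{thm:level} we show:
\begin{itemize}
\item[$\bullet$] On any non-hyperelliptic component, and for any division of the zeros into two non-empty groups, almost every leaf is determined by its periods together with a homology basis modulo a fixed integer.
\end{itemize}
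When all zeros move independently, results of this kind are due to McMullen (\cite{Mc}) and Calsamiglia--Deroin--Francaviglia (\cite{CDF}) for the principal stratum, and to Winsor (\cite{W1}) for the non-hyperelliptic components with a zero of odd order. We use Winsor's theorem for two odd zeros. The idea of carrying a slit along a leaf, and the induction by handles and by splitting zeros, are also his. Our additions are the case of $\Omega\mathcal M_3(2,2)$, which \cite{W1} identifies as the missing base case, and the treatment of zeros that are forced to move together. The walks by small symplectic shears in Section~\ref{sec:base} resemble those in~\cite{W2}.

\medskip
\noindent{\bf Part II: Almost invariant densities.}
Part~I concerns generic periods, whereas torus coverings have the most special periods possible. The bridge is the measure classification of \cite{EM} and \cite{EMM}. If the gap were not uniform, there would be two almost invariant probability densities with disjoint supports. We show that both equidistribute in the stratum, however small their supports are. A localized form of Burger's argument for relative property~(T) (\cite{Bu}) then shows that they are almost constant along the leaves. By Part~I they are almost functions of the periods. In the spirit of the transfer principle of \cite{Ka} and \cite{CDF}, they define almost invariant functions on closed orbits in a homogeneous space. This contradicts the theorems of Kazhdan and Selberg.

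\part*{Part I: Moving a group of zeros}

We state the main theorem of this part in Section~\ref{sec:leaves} and prepare two surgeries in Section~\ref{sec:surgery}. The proof is an induction. It starts in Section~\ref{sec:base} and is completed in Section~\ref{sec:induction}.

\section{Periods, markings and leaves}\label{sec:leaves}

Let $\cH$ be a non-hyperelliptic component of the area one locus of a stratum of genus $g\ge3$, with labeled zeros. By \cite{KZ} a stratum has one such component, unless all orders are even and $g\ge4$, when there are two, distinguished by spin parity. The labels create no further components (see the remark after Lemma~\ref{le:prong}). We use throughout that $\SL$ acts ergodically on connected finite covers of strata and of orbit closures.

Fix a partition $\Sigma=A\sqcup B$ of the zeros into non-empty sets. For $c\in H_1(X,\Sigma;\ZZ)$ let $w(c)$ be the sum of the coefficients of $\partial c$ at the points of~$B$, and put $\Lambda=\ker w$. The deformation $\Rel_v$, for $v\in\RR^2$, adds $w(c)v$ to the period of~$c$. It is defined at~$X$ if the straight path from $0$ to~$v$ lifts to the stratum. These deformations sweep out the \emph{leaves} of a foliation, along which the periods of $\Lambda$ are constant. We have $h\,\Rel_v=\Rel_{hv}\,h$ for $h\in\SL$.

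The lattice $\Lambda$ contains $H_1=H_1(X,\ZZ)$, with quotient of rank $r=|\Sigma|-2$. A \emph{marking} is a symplectic basis $a_1,b_1,\dots,a_g,b_g$ of $H_1$ together with lifts $c_1,\dots,c_r$ of a fixed basis of the quotient. We use the same letter for a class and its period. The periods of a marking thus form a point of
\[
\Omega\;=\;\Bigl\{x=(a_i,b_i,c_j)\in(\RR^2)^{2g+r}\;:\;\sum_i a_i\wedge b_i=1\Bigr\}.
\]
Changes of marking form the group $\Gamma=\Sp(2g,\ZZ)\ltimes\ZZ^{2gr}$, whose action on $\Omega$ commutes with~$\SL$. Let $\Gamma(N)$ be its principal congruence subgroup of level~$N$. It acts transitively on the primitive vectors of $H_1$ in a given class modulo~$N$. For $\la u,\beta\ra=0$ we have the symplectic transformation
\[
E(u,\beta):\;y\;\longmapsto\;y+\la u,y\ra\,\beta+\la\beta,y\ra\,u\,.
\]

A statement about \emph{generic}~$x$ is one that holds outside a $\Gamma$-invariant null set. For generic~$x$, linearly independent classes in $\Lambda$ have non-parallel periods. In particular a marking is determined by its periods. We often fix a generic~$x$ and vary the marking.

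\begin{Lemma}\label{le:dense}
Let $x$ be generic and choose $k\ge2$ of the pairs $(a_i,b_i)$. Their orbit under any finite index subgroup of $\Sp(2k,\ZZ)$ is dense among all $k$-tuples of pairs with the same total area. In particular, the values taken by one pair are dense in $(\RR^2)^2$. Moreover, $\Gamma(N)x$ is dense in~$\Omega$.
\end{Lemma}

\begin{proof}
A non-zero level set of the area is $\Sp(2k,\RR)/\Sp(2k-2,\RR)$, so Moore's ergodicity theorem (\cite{Zi}) applies. The last claim follows because the absolute periods are dense in~$\RR^2$.
\end{proof}

A \emph{flow box} is a relatively compact open set of marked surfaces which in period coordinates has the form $U\times D$. Here $U\subset\Omega$, and $D\subset\RR^2$ is a convex set of values of the period of a class with $w=1$. Its \emph{plaques} $\{x\}\times D$ lie in leaves.

Let $\cH_N$ be a connected component of the space of surfaces in $\cH$ with a marking modulo~$\Gamma(N)$. We say that $(\cH,A,B)$ \emph{has level~$N$} if, for generic~$x$, the surfaces in $\cH_N$ with periods in $\Gamma(N)x$ form a single leaf. This does not depend on the choice of component. We denote the image of this leaf in $\cH$ by $\ell(x)$. Then $\ell(hx)=h\ell(x)$ almost everywhere, and we extend $\ell$ to all positive areas by scaling.

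\begin{Thm}\label{thm:level}
Every triple $(\cH,A,B)$ has level~$N$ for some~$N$.
\end{Thm}

The property can be checked in a single flow box.

\begin{Lemma}\label{le:criterion}
Suppose that in some flow box the plaques over $x$ and $\gamma x$ lie on the same leaf of~$\cH$, for generic $x\in U$ and all $\gamma\in\Gamma(N)$ with $\gamma x\in U$. Then $(\cH,A,B)$ has level~$N$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{le:dense}, assigning to $x\in U$ the leaf of its plaque extends to a $\Gamma(N)$-invariant map $\ell$ on generic points of~$\Omega$. For $h$ close to the identity, $\ell(hx)=h\ell(x)$ holds on a smaller open set. It therefore holds almost everywhere, and then for every~$h$.

Let $\cH_N$ be the component containing the flow box. Since generic periods determine the marking, a generic surface in $\cH_N$ with periods~$x$ lies over $\ell(x)$ exactly when its leaf in $\cH_N$ meets the flow box. These surfaces form an invariant set of positive measure, hence of full measure. To conclude, cover $\cH_N$ by countably many flow boxes.
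\end{proof}

In particular, every multiple of a level is a level.

\section{Surgeries along a leaf}\label{sec:surgery}

Let $z$ be a zero of order $m\ge0$, let $0\le j\le m$, and let $u\in\RR^2$ be non-zero. Choose $j+1$ consecutive rays from $z$ in direction~$u$, and suppose that their initial segments with holonomy~$u$ meet no further zero. Cut along these segments and close up each of the $j+1$ sectors between them. This \emph{splits}~$z$ into zeros $z_1,z_2$ of orders $m-j$ and~$j$, joined by a saddle connection~$\delta$ with holonomy~$u$. The old periods are unchanged, with $z_1$ in place of~$z$.

If $u\wedge u'>0$, we may also cut along~$\delta$ and insert a cylinder with circumference~$u$ and crossing vector~$u'$. This \emph{adds a handle}. It produces a zero of order $m+2$ and adds to $H_1$ an orthogonal summand with periods $u,u'$.

Suppose all orders are even. Splitting into even orders preserves the parity, and adding a handle changes it by~$j$. Splitting and then gluing in a slit torus along~$\delta$ changes it by one. See \cite[Section~4.2]{KZ} and \cite[Sections~8, 10 and~14]{EMZ}.

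The choice of rays amounts to the choice of one of the $m+1$ rightward horizontal rays at~$z$, called \emph{prongs}. For a triple $(\cH,A,B)$ and $z\in A$ we consider the condition
\begin{equation}\label{eq:parity}
\text{$z$ has even order, or $B$ contains a zero of odd order.}
\end{equation}

\begin{Lemma}\label{le:prong}
If \eqref{eq:parity} holds, the loops in almost every leaf permute the prongs at $z$ transitively.
\end{Lemma}

\begin{proof}
Choose $z'\in B$ of order~$m'$, with $m'$ odd if $m$ is odd. First consider surfaces on which $z$ and $z'$ arise by splitting a zero of order $m+m'$ with a short vector~$v$. Move $B$ so that $v$ runs around a circle. The path closes after $m+m'+1$ turns. Up to sign, it shifts the prongs at~$z$ by $m'$ modulo $m+1$.

Next, do the same in genus $g-1$ with orders $m-1$ and $m'-1$, and glue in a torus slit along~$v$. This path closes after $m+m'-1$ turns and shifts the prongs by $m'-2$. By our choice, $\gcd(m',m'-2,m+1)=1$.

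Surfaces of the first kind occur in~$\cH$, since we can start from a non-hyperelliptic surface of the right parity. The same reason gives surfaces of the second kind, with two cases left over. If $g=4$ and all orders are even, the stratum has no hyperelliptic component, and both parities are available in genus three. If $g=3$, the stratum is connected unless $m=m'=2$, and in that case the first loop suffices.

Each kind forms an open set, which almost every $\SL$-orbit meets. The action carries loops in leaves to loops in leaves with the same shift.
\end{proof}

If $m=m'$, letting $v$ make $(m+m'+1)/2$ turns in the splitting, with the other zeros fixed, exchanges $z$ and~$z'$. So labeling the zeros does not disconnect~$\cH$. If there are only two zeros, it does not disconnect a generic leaf either.

The next lemma adapts an observation of Winsor (\cite{W1}). Zeros created from $z$ are put in~$A$.

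\begin{Lemma}\label{le:slit}
Assume \eqref{eq:parity}. Let $L$ be a generic leaf, and suppose that $u$ is not parallel to the period of any non-zero class in~$\Lambda$. Then all surfaces obtained from $L$ by splitting~$z$ with given $(j,u)$ lie on one leaf. The same holds for adding a handle with given $(j,u,u')$.
\end{Lemma}

\begin{proof}
The cover $\widehat L$ of $L$ given by choosing a prong is connected, by Lemma~\ref{le:prong}. Let $K\subset\widehat L$ be the set of surfaces with a saddle connection from $A$ to $B$ of holonomy~$tu$, where $0<t\le1$. On its complement the surgery is defined and continuous, and the periods of the new lattice $\Lambda$ are constant. It suffices to show that this complement is connected.

By hypothesis, every saddle connection parallel to~$u$ joins $A$ and~$B$. On a given surface, all of them have the same holonomy when oriented from $A$ to~$B$. Thus $K$ is closed, and is locally a single segment in direction~$u$ with coordinate~$t$. Moving $B$ in direction~$u$ lengthens these saddle connections. A straight motion can only be stopped by a parallel saddle connection that shrinks to a point (\cite{MW}). So each component of~$K$ continues to a free endpoint at $t=1$. A path crossing $K$ can be diverted around this endpoint.
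\end{proof}

\section{The odd component of $\Omega\mathcal M_3(2,2)$}\label{sec:base}

\begin{Prop}\label{prop:base}
The odd component of $\Omega\mathcal M_3(2,2)$ has level two.
\end{Prop}

We write $A$ and $B$ for the two zeros and fix a generic~$x$. Consider orthogonal decompositions $H_1=T_1\oplus T_2\oplus T_3$ into sublattices of rank two with positive areas~$\alpha_i$. We also write $T_i$ for the torus $\RR^2/T_i$. Slit the three tori along the same vector~$v$ and glue them cyclically. The result lies in the odd component. Its leaf $L(T_1,T_2,T_3)$ does not depend on~$v$.

\begin{Lemma}\label{le:move}
The leaf $L(T_1,T_2,T_3)$ is symmetric in its arguments. Suppose that all $\alpha_i\ge1/10$, and let $u_1\in T_1$ and $u_2\in T_2$ be primitive with $|u_1\wedge u_2|\le10^{-4}$. Then applying $E(u_1,\pm2u_2)$ to the decomposition does not change the leaf.
\end{Lemma}

\begin{proof}
Choose primitive vectors $u_i\in T_i$ and put $w_{ij}=|u_i\wedge u_j|$. One of the maps $E(u_i,\pm u_j)$ transfers the area $w_{ij}$ from $T_i$ to~$T_j$. We call it $[i\to j]$. These maps fix all the $u_k$ and commute, and $[j\to i]$ is the inverse of $[i\to j]$.

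\emph{Rings.} Slit $T_1$ and $T_3$ along~$u_2$, and identify the two ends of each slit to form $A$ and~$B$ respectively. Cut $T_2$ into two cylinders of circumference~$u_2$, and use them to join the slit tori in a ring. We call $T_2$ the \emph{center} of the ring. The absolute periods are given by $T_1\oplus T_2\oplus T_3$. Passing height and twist from one cylinder to the other is a motion in the leaf.

Let the height and twist of one cylinder tend to zero. The limit lies in $\Omega\mathcal M_3(4)$, and is also the limit of three cyclically glued tori with $v=tu_2$ as $t\to1$. In both families a single saddle connection shrinks. Near the limit, both families therefore consist of splittings of this one surface, and these splittings form a connected set (\cite[Section~8]{EMZ}). Hence the ring lies on the leaf of the three glued tori. Collapsing the other cylinder gives the other cyclic order. This proves the symmetry.

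\emph{A handle at~$B$.} Suppose $w_{23}<\alpha_3$. The closed geodesics of $T_3$ in direction~$u_3$ that miss the slit form a cylinder $C_3$ of area $\alpha_3-w_{23}$. The rest of $T_3$ is a parallelogram with sides $u_2,u_3$. Remove $C_3$ and glue the two $u_3$-sides together. We obtain a surface $X'\in\Omega\mathcal M_2(2)$, made of the slit torus $T_1$ and one cylinder of circumference~$u_2$ and area $\alpha_2+w_{23}$. The periods of the three pieces are obtained from the decomposition by $[3\to2]$.

The ring is recovered by inserting $C_3$ in a slit with holonomy $u_3$ on~$X'$. Moving this slit is a motion in the leaf. Its possible starting points form the complement of three segments ending at~$A$, which is connected. So the leaf depends only on $X'$ and~$C_3$.

\emph{Changing the center.} Suppose also $w_{12}+w_{13}<\alpha_1$. The same reasoning shows that $X'$ contains a cylinder $C_1$ of circumference~$u_1$ and area $\alpha_1-w_{12}$, whose complement is a torus slit along~$u_1$. Passing to this description applies $[1\to2]$. The slit with holonomy $u_3$ fits inside~$C_1$. Placing it there gives a ring whose center has circumference~$u_1$, and reading off its decomposition applies $[1\to3]$.

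By symmetry, $[i\to j][j\to k][i\to k]$ preserves the leaf for every ordering $(i,j,k)$, provided that all three numbers $w_{12},w_{13},w_{23}$ are less than half the smallest area. Under the hypotheses of the lemma, Minkowski's theorem gives a primitive $u_3\in T_3$ with
\[
w_{13},\,w_{23}\;\le\;\sqrt{w_{12}\alpha_3}\;\le\;1/100.
\]
We may then use the orderings $(1,2,3)$ and $(3,1,2)$ in succession. The product is $[1\to2]^2$. Exchanging the first two indices gives its inverse.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
Consider markings in a fixed class modulo~$2$, and put $T_i=\ZZ a_i+\ZZ b_i$. Call a marking \emph{balanced} if all $\alpha_i>1/5$. By Lemma~\ref{le:criterion} it suffices to show that all balanced markings give the same leaf.

By \cite{Ig}, the level two subgroup of $\Sp(2g,\ZZ)$ is generated by its elements acting on a single~$T_i$, and by the maps $E(u,\pm2u')$ with $u,u'$ basis vectors in different~$T_i$. We first compare balanced markings with the same~$a_1$.

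Suppose that they induce the same basis of $a_1^\perp/\ZZ a_1$. Their decompositions then differ by $E(a_1,2\beta)$ with $\beta\in T_2\oplus T_3$. The Euclidean algorithm gives bases of $T_2$ and $T_3$ consisting of vectors $f$ with $|a_1\wedge f|\le10^{-4}$. Walk from $0$ to~$\beta$ by steps $\pm f$, keeping each coordinate within one of the straight segment. The areas are affine functions of the position, so they stay above $1/10$. The vectors $f$ change only by multiples of~$a_1$. Lemma~\ref{le:move} therefore applies at every step, and the two leaves agree.

Next we claim that, starting from any marking and applying $E(a_1,2\beta)$, the values of $(a_2\wedge a_3,\alpha_2,\alpha_3)$ are dense in~$\RR^3$. Let $p,p',q,q'$ be the wedge products of $a_1$ with $a_2,b_2,a_3,b_3$. The possible increments are generated by twice the vectors
\[
(q,p',0),\qquad(0,-p,0),\qquad(-p,0,q'),\qquad(0,0,-q).
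\]
These span $\RR^3$, and the relation between them has coefficients $p,p',q,q'$. These coefficients are linearly independent over~$\QQ$, so the claim follows from Kronecker's theorem.

Thus every basis of $a_1^\perp/\ZZ a_1$ in the given class has a balanced lift, and so determines a leaf. We can choose the lift with all $\alpha_i$ close to $1/3$ and with $a_2\wedge a_3$ close to zero. By Lemma~\ref{le:move} the leaf is unchanged by $E(a_2,\pm2a_3)$. The other generators of this form are treated in the same way, and the remaining ones preserve the decomposition. The leaf therefore depends only on~$a_1$.

For each of the six basis vectors $u$ we now have a function $\ell_u$ on all markings in the class. It gives the leaf of any balanced marking with the same~$u$. Let $u\in T_i$ and $u'\in T_j$ with $i\ne j$. Any marking can be balanced while keeping both vectors, by applying $E(u,2\beta)$ and then $E(u',2\beta')$ with $\beta,\beta'$ in the third summand. Hence all six functions coincide. Each generator of $\Gamma(2)$ fixes a basis vector, so this function is constant.
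\end{proof}

\section{Adding handles and splitting zeros}\label{sec:induction}

\begin{Prop}\label{prop:two}
Theorem~\ref{thm:level} holds if there are exactly two zeros.
\end{Prop}

\begin{proof}
Suppose the orders are odd. By \cite[Theorem~1.1]{W1}, all surfaces in the unlabeled component with given generic absolute periods, up to $\Sp(2g,\ZZ)$, lie on one leaf. By the remark after Lemma~\ref{le:prong}, the level is one.

For even orders $m_A\ge m_B$ we use induction on~$g$, starting with Proposition~\ref{prop:base}. Let $g\ge4$, so that $m_A\ge4$.

\emph{Surfaces with two handles.} Take a surface $X''$ of genus $g-2$ with orders $m_A-4$ and~$m_B$, and two short non-parallel vectors $a_1,a_2$. There are two ways to attach cylinders with these circumferences. We can insert them in two slits issuing from~$A$. Or we can remove the parallelogram spanned by $a_1,a_2$ at~$A$, and join each pair of opposite sides by a cylinder.

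In both cases each of the two cylinders is a handle, added to a surface that still carries the other cylinder. This is seen by shrinking the corresponding vector $a_i$ to zero. We have $j=0$ in the first case and $j=1$ in the second, so one of the constructions has the parity of~$\cH$. In a hyperelliptic component with two zeros, the involution preserves every cylinder and exchanges the zeros. Our cylinders have only~$A$ on their boundary. Hence the constructed surface lies in~$\cH$, and both surfaces of genus $g-1$ lie in non-hyperelliptic components. Let $N$ be a common level for the latter.

Let $b_1,b_2'$ be the crossing classes, and put $T_1=\ZZ a_1+\ZZ b_1$ and $T_2=\ZZ a_2+\ZZ b_2'$, with areas $\alpha_1,\alpha_2$. The only intersection number between $T_1$ and $T_2$ that can be non-zero is $\la b_1,b_2'\ra$. Adding a suitable multiple of $a_1$ to $b_2'$ gives a class $b_2$ such that $a_1,b_1,a_2,b_2$ and a symplectic basis $a_3,\dots,b_g$ of $H_0=H_1(X'',\ZZ)$ form a marking. Up to a fixed change of marking, the situation is symmetric in the indices $1$ and~$2$.

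For generic $x$ with $0<\alpha_i<1$, take the leaf of genus $g-1$ determined by the periods of $T_i^\perp$, and add the handle~$T_i$. By Lemma~\ref{le:slit} this defines a leaf $\ell_i(x)$. It depends only on $a_i$, on $T_i$, and on the marking modulo~$N$. Put $I=(\frac15,\frac14)$. There is an open interval $I_0$ such that
\begin{equation}\label{eq:agree}
\ell_1(x)=\ell_2(x)\qquad\text{if}\quad\alpha_1,\alpha_2\in I\quad\text{and}\quad a_1\wedge a_2\in I_0\,.
\end{equation}
Indeed, this holds for the periods of the constructed surfaces, where the twists of the cylinders are arbitrary. The general case follows by moving $(a_1,a_2)$ with $\SL$, and the periods of $H_0$ with Lemma~\ref{le:dense}.

\emph{Forgetting the crossing class.} We claim that, among markings in one class modulo $N^2$ with $\alpha_1\in I$, the leaf $\ell_1$ depends only on~$a_1$.

First replace $b_1$ by $b_1+N\beta_1$, where $\beta_1\in T_1^\perp$ is primitive and congruent to $a_3$ modulo~$N$. Suppose that $\alpha_1\in I$ before and after. Changing the marking of $T_1^\perp$ within its class modulo~$N$, we may assume $a_3=\beta_1$. By Lemma~\ref{le:dense} for the second and fourth pairs, we may also assume $\alpha_2\in I$ and $a_1\wedge a_2\in I_0$. The map $E(a_1,Na_3)$ fixes $T_2$ pointwise and so preserves~$\ell_2$. By \eqref{eq:agree} it preserves~$\ell_1$.

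In general, $b_1$ changes by $N^2\beta$ with $\beta\in a_1^\perp/\ZZ a_1$, a lattice of rank at least six. Choose a basis of this lattice such that $\beta$ is a multiple of the first vector. Choose $\beta_1\equiv a_3$ modulo~$N$ such that every common prime factor of its second and third coordinates divides~$N$. Then $\beta_1$ and $\beta_2=\beta_1-N\beta$ are primitive. Using the remaining coordinates, we can arrange $a_1\wedge(b_1+N\beta_1)\in I$. Since $b_1+N\beta_1=(b_1+N^2\beta)+N\beta_2$, the claim follows.

Consequently $\ell_i$ extends from $\{\alpha_i\in I\}$ to a function $\hat\ell_i$ of all generic~$x$, invariant under the stabilizer of $a_i$ in $\Gamma(N^2)$. We have $\hat\ell_1=\hat\ell_2$ whenever $a_1\wedge a_2\in I_0$, because the maps $E(a_i,N^2\beta)$ with $\beta\in H_0$ bring both areas into~$I$ without changing $a_1$ or~$a_2$.

\emph{Changing the core class.} The map $\gamma=E(b_1,N^2a_3)$ sends $a_1$ to $a_1-N^2a_3$. It fixes~$a_2$, and so preserves~$\hat\ell_2$. It commutes with the level $N^2$ changes of the second and fourth pairs, which preserve~$\hat\ell_1$. By Lemma~\ref{le:dense}, such a change puts both $a_1\wedge a_2$ and $(a_1-N^2a_3)\wedge a_2$ in~$I_0$. Hence $\gamma$ preserves~$\hat\ell_1$.

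The stabilizer of $a_1$ in $\Gamma(N^2)$ has finite index in the integral points of a maximal parabolic subgroup. The conjugates of $\gamma$ under its Levi part generate a finite index subgroup of the opposite integral Heisenberg group. So the group preserving $\hat\ell_1$ contains a non-trivial element of each root subgroup. By Tits' theorem (\cite{Ti}) it has finite index in $\Sp(2g,\ZZ)$, and by the congruence subgroup theorem (\cite{BMS}) it contains some $\Gamma(N')$. Lemma~\ref{le:criterion} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:level}]
We use induction on the number of zeros. By Proposition~\ref{prop:two} and symmetry we may assume $|A|\ge2$. Choose $z_1,z_2\in A$, with orders of equal parity if possible. If this is not possible, the total order of $A$ is odd, and $B$ contains a zero of odd order. In both cases the merged zero satisfies~\eqref{eq:parity}. By the classification of components, $\cH$ is reached by splitting this zero in a non-hyperelliptic component~$\cH'$. Let $N$ be a level of $\cH'$, and let $\Gamma'$ be its group of changes of marking.

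Write $x=(x',c)$, where $c$ is the period of~$\delta$. Splitting the leaf determined by $x'$ with the vector~$c$ defines a leaf $\ell(x)$, by Lemma~\ref{le:slit}. This function is $\SL$-equivariant and $\Gamma'(N)$-invariant. It gives the leaves of the plaques in a flow box~$W$, on which we may assume $c$ to be close to a short horizontal vector. By Lemma~\ref{le:criterion}, it remains to prove invariance under $c\mapsto c+\beta$ for $\beta$ in a finite index subgroup of~$H_1$.

By Poincar\'e recurrence in~$\cH_N$, the image of $W$ under the Teichm\"uller flow meets $W$ at some large time. On an open part of the intersection, the two markings differ by a fixed element of $\Gamma(N)$. This element changes~$c$, which is long in one marking and short in the other. Hence there is $\beta\ne0$ such that $\ell(x',c+\beta)=\ell(x',c)$ for generic~$x$ in an open set. After a fixed symplectic change of coordinates, $\beta=ka_1$ with $k\ge1$.

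The set where this equality holds is invariant under $\SL$ and under the stabilizer of $a_1$ in $\Gamma'(N)$. Generic orbits of this stabilizer are dense among the points with given $(a_1,c)$. To see this, first adjust $b_1$ with the maps $E(a_1,\cdot)$, then the other pairs with Lemma~\ref{le:dense}, and finally the other relative periods. So the equality holds for all generic~$x$ with $c\wedge a_1$ in some open interval~$I$. By $\Gamma'(N)$-invariance,
\[
\ell(x',c+ka)=\ell(x',c)\qquad\text{if $a\equiv a_1 \bmod N$ is primitive and $c\wedge a\in I$.}
\]
Take such a primitive~$a$ in the span of the first and third pairs. Then $a^*=a-Na_2$ is also primitive, and
\[
c+ka\;=\;(c+kNa_2)+ka^*.
\]
By Lemma~\ref{le:dense}, we can choose $a$ so that both $c\wedge a$ and $(c+kNa_2)\wedge a^*$ lie in~$I$. Hence $\ell$ is invariant under $c\mapsto c+kNa_2$ for all generic~$x$. The $\Gamma'(N)$-orbit of $kNa_2$ generates a finite index subgroup of~$H_1$.
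\end{proof}

\part*{Part II: Almost invariant densities}

We now pass from generic periods to torus coverings. Sections~\ref{sec:invariance} and~\ref{sec:transfer} show that two almost invariant densities cannot have disjoint supports. The theorems on Hurwitz spaces are deduced in Section~\ref{sec:hurwitz}.

\section{Equidistribution and invariance along the leaves}\label{sec:invariance}

Fix $(\cH,A,B)$ and a level $N\ge3$, so that $\cH_N$ is a manifold. Its Masur--Veech probability measure $\mu$ has the form $\lambda\otimes dv$ in flow boxes, where $\lambda$ is an invariant measure on~$\Omega$.

Call $x\in\Omega$ \emph{discrete} if its entries generate a lattice in~$\RR^2$. In that case $\Omega_x=\Gamma(N)\,\SL\,x$ is a locally finite union of $\SL$-orbits, since the wedge products of the entries stay in a fixed discrete group. Let $\lambda_x$ be Haar measure on each of these orbits. Let $M_x\subset\cH_N$ be the set of surfaces with periods in~$\Omega_x$. They are torus coverings with $A$ over one point and $B$ over another. Thus $M_x$ is a finite union of orbit closures. It carries the finite measure $m_x=\lambda_x\otimes dv$, which is preserved by $\SL$ and by the maps~$\Rel_v$.

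Fix a sequence of discrete points~$x_k$, and write $M_k$, $m_k$, $\lambda_k$ for the associated objects. A sequence of probability densities $F_k\in L^1(M_k,m_k)$ is \emph{admissible} if
\begin{itemize}
\item[(i)] $\|hF_k-F_k\|_1\to0$, uniformly for $h$ in compact subsets of $\SL$;
\item[(ii)] for each proper orbit closure $Z\subset\cH$, the density $F_k$ vanishes almost everywhere over~$Z$ when $k$ is large.
\end{itemize}
We put $u_k=\sqrt{F_k}$. Then $\|hu_k-u_k\|_2\to0$, uniformly on compact sets.

\begin{Prop}\label{prop:equi}
For an admissible sequence, the probability measures $F_km_k$ converge weakly to~$\mu$.
\end{Prop}

\begin{proof}
Let $Z$ be a proper orbit closure or the empty set. By \cite[Proposition~2.13]{EMM} there is an ${\rm SO}(2)$-invariant function $f\ge1$, finite exactly off~$Z$, whose sublevel sets are relatively compact in the complement of~$Z$, and which satisfies $Pf\le f/2+b$. Here $b$ is a constant and $P$ is the average over a suitable double coset of ${\rm SO}(2)$. We pull $f$ back to~$\cH_N$.

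The operator $P$ is self-adjoint, and $\la Pu_k,u_k\ra\to1$. For $R>0$ and large~$k$, Schur's test with the weight $f+R$ gives
\[
\la Pu_k,u_k\ra\;\le\;\int F_k\,\frac{P(f+R)}{f+R}\,dm_k\;\le\;1+\frac bR-\frac12\int F_k\,\frac f{f+R}\,dm_k\,.
\]
So the mass of $\{f\ge R\}$ is at most $4b/R+o(1)$. Every limit is therefore an invariant probability measure that gives no mass to any proper orbit closure. The ergodic invariant measures on the stratum are the affine measures of orbit closures (\cite{EM}), and there are countably many (\cite[Proposition~2.16]{EMM}). Hence the limit projects to the Masur--Veech measure. It is then absolutely continuous, and equals $\mu$ by ergodicity.
\end{proof}

Define
\[
\Delta_k(v)\;=\;\int\bigl|F_k(\Rel_vX)-F_k(X)\bigr|\,dm_k(X),
\]
where the integral is over the domain of $\Rel_v$.

\begin{Prop}\label{prop:rel}
For an admissible sequence, $\Delta_k(v)\to0$ for every $v\in\RR^2$.
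\end{Prop}

\begin{proof}
The maps $\Rel_v$ do not form a group action, so we use Fourier analysis one flow box at a time. It suffices to prove convergence along an arbitrary free ultrafilter, and all limits in this proof are taken along it.

Let $a$ be a smooth real function with compact support in a flow box. We regard $au_k$ as a function on $U\times\RR^2$ and take its Fourier transform in the second variable. Fix a smooth non-decreasing function $\eta$ with $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$. For $b\in C^\infty(S^1)$ and $R\in\mathbb N$, put $b_R(\xi)=b(\xi/|\xi|)\,\eta(|\xi|/R)$ and
\[
\theta(a,b)\;=\;\lim_R\,\lim_k\iint b_R(\xi)\,\bigl|\widehat{au_k}(x,\xi)\bigr|^2\,d\xi\,d\lambda_k(x)\,.
\]
The Lipschitz constant of $b_R$ is $O(1/R)$. So the commutator of the Fourier multiplier $b_R$ with a smooth compactly supported function has norm $O(1/R)$, uniformly in~$k$. It follows that $\theta(a,b)=\sum_j\theta(aa_j,b)$ for every locally finite smooth partition $\sum a_j^2=1$ subordinate to flow boxes.

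A change of flow box locally translates each plaque, which does not affect $|\widehat{au_k}|$ when $a$ has small support. Therefore $\theta(b)=\sum_j\theta(a_j,b)$ does not depend on the partition. It is a positive measure on $S^1$ of mass at most one.

An element $h\in\SL$ carries flow boxes to flow boxes, almost fixes~$u_k$, and acts on frequencies by its inverse transpose. It distorts the cutoff $\eta(|\xi|/R)$ only on an annulus $R/C\le|\xi|\le CR$. The mass of this annulus tends to zero in the iterated limit, because the limiting mass of $\{|\xi|\ge R\}$ is monotone in~$R$. Hence $\theta$ is invariant under the action of $\SL$ on directions. This forces $\theta=0$.

So no mass of $\widehat{au_k}$ escapes to infinite frequency. By Plancherel's theorem,
\[
\lim_{v\to0}\,\lim_k\,\bigl\|(au_k)(x,\cdot+v)-au_k\bigr\|_2=0 .
\]
The measures $F_km_k$ are tight by Proposition~\ref{prop:equi}, so $\lim_k\Delta_k(v)\to0$ as $v\to0$. On the other hand,
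\[
|\Delta_k(hv)-\Delta_k(v)|\;\le\;2\,\|hF_k-F_k\|_1\,.
\]
Thus $\lim_k\Delta_k(v)$ is constant on $\RR^2\smallsetminus\{0\}$, and it must vanish.
\end{proof}

For a flow box $W=U\times D$ in~$\cH_N$, let $\varphi_k(x)$ be the average of $F_k$ on the plaque over~$x$. The two propositions and dominated convergence give
\begin{equation}\label{eq:plaque}
\|F_k-\varphi_k\|_{L^1(W,m_k)}\to0\,,\qquad\varphi_k\lambda_k\to\lambda\quad\text{on $U$,}
\end{equation}
where the second limit is against compactly supported continuous functions. The next statement is the only place where Part~I is used.

\begin{Cor}\label{cor:periods}
Let $h\in\SL$ and $\gamma\in\Gamma(N)$. If $K$ is a compact subset of $U\cap(h\gamma)^{-1}U$, then
\[
\int_K\bigl|\varphi_k(h\gamma x)-\varphi_k(x)\bigr|\,d\lambda_k(x)\;\longrightarrow\;0\,.
\]
\end{Cor}

\begin{proof}
By condition~(i), the function $\varphi_k(h\gamma x)$ agrees asymptotically in $L^1$ with the plaque average in the flow box $h^{-1}W$, with its marking changed by~$\gamma^{-1}$. By Theorem~\ref{thm:level}, the plaques of the two boxes over a generic~$x$ are joined by a path in a leaf of~$\cH_N$. The path transports one marking to the other, since they have the same periods.

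Cover the path by a finite chain of flow boxes. The same chain joins the plaques over all points of a neighborhood of~$x$, including the discrete ones. By \eqref{eq:plaque}, the averages over overlapping plaques agree asymptotically in~$L^1$. So the claim holds on this neighborhood.

Finitely many such neighborhoods cover $K$ up to a compact set of arbitrarily small $\lambda$-measure. By the second part of \eqref{eq:plaque}, applied to both boxes, the contribution of that set is arbitrarily small in the limit.
\end{proof}

\section{Transfer to a homogeneous space}\label{sec:transfer}

The group $G=\Sp(2g,\RR)\ltimes\RR^{2gr}$ acts transitively on~$\Omega$. Let $x_0$ be the point whose first two entries are the standard basis of $\RR^2$ and whose other entries vanish. Its stabilizer is
\[
J\;=\;\Sp(2g-2,\RR)\ltimes\RR^{(2g-2)r}.
\]
Let $S\cong\SL$ be the subgroup of $G$ acting on the first pair. It commutes with~$J$, and its right action on $G/J=\Omega$ is the linear action on periods, up to transposition.

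The space $Y=\Gamma(N)\backslash G$ has finite volume. Normalize Haar measure $dj$ on $J$ so that $\nu=\lambda\otimes dj$ is a probability measure on~$Y$. Let $O_k\subset Y$ be the image of $\{y\in G:yx_0\in\Omega_{x_k}\}$, with the measure $\nu_k=\lambda_k\otimes dj$. It is a closed orbit of $S\times J$.

\begin{Lemma}\label{le:homog}
The measures $\nu_k$ are finite. There are $c>0$ and a compactly supported probability measure $\rho$ on $S\times J$ such that, for all~$k$ and all $f\in L^2(O_k,\nu_k)$ of mean zero,
\[
\int\|sf-f\|_2^2\,d\rho(s)\;\ge\;2c\,\|f\|_2^2\,.
\]
\end{Lemma}

\begin{proof}
The two coordinate vectors of $x_k=yx_0$ span a rational plane in $\RR^{2g+r}$. Its stabilizer $y(S\times J)y^{-1}$ is defined over~$\QQ$ and has no characters. So $O_k$ has finite volume, by the theorem of Borel and Harish-Chandra.

Since $g\ge3$, the group $J$ has property~(T) (\cite[Chapter~1]{BHV}). This gives a uniform gap on the orthogonal complement of the $J$-invariant functions. The factor $ySy^{-1}$ is the special linear group of the rational plane, and $\Gamma(N)$ meets it in a congruence subgroup. The $J$-invariant functions therefore live on a congruence quotient of~$\SL$, where Selberg's bound $\lambda_1\ge3/16$ (\cite{Se}) gives a uniform gap. Take for $\rho$ a product of measures on $S$ and $J$ realizing the two gaps.
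\end{proof}

\begin{Thm}\label{thm:disjoint}
There are no two admissible sequences $F_k,F_k'$ on the same spaces~$M_k$ with $F_kF_k'=0$ for all~$k$.
\end{Thm}

\begin{proof}
Suppose there are. Fix a flow box $W=U\times D$ and $\epsilon>0$ with $\epsilon+2\epsilon/c<1$. By Lemma~\ref{le:dense}, the set $\{y\in G:yx_0\in U\}$ projects to an open subset of full measure in~$Y$. Choose a continuous $\chi\ge0$ with compact support in this set such that
\[
\Psi(y)=\sum_{\gamma\in\Gamma(N)}\chi(\gamma y)\quad\text{satisfies}\quad\Psi\le1\quad\text{and}\quad\int_Y\Psi\,d\nu\ge1-\epsilon .
\]
Define a function on $O_k$ by
\[
\Phi_k(y)\;=\;\sum_{\gamma\in\Gamma(N)}\chi(\gamma y)\,\varphi_k(\gamma yx_0)\,,
\]
and define $\Phi_k'$ in the same way from~$F_k'$. Both are supported in a fixed compact set. By \eqref{eq:plaque}, $\Phi_k\nu_k$ and $\Phi_k'\nu_k$ converge to $\Psi\nu$.

For $s\in S\times J$ we have
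\[
\Phi_k(y)\Psi(ys)-\Phi_k(ys)\Psi(y)=\sum_{\gamma,\gamma'}\chi(\gamma y)\chi(\gamma'ys)\bigl(\varphi_k(\gamma yx_0)-\varphi_k(\gamma'ysx_0)\bigr).
\]
Integrate the absolute values over $O_k$ and unfold the sum over~$\gamma$. Only a fixed finite set of $\gamma'$ then contributes, and each term tends to zero by Corollary~\ref{cor:periods}. Consequently
\[
\limsup_k\|s\Phi_k-\Phi_k\|_1\le\int_Y\Bigl(\Psi(y)\bigl(1-\Psi(ys)\bigr)+\Psi(ys)\bigl(1-\Psi(y)\bigr)\Bigr)d\nu\le2\epsilon .
\]
Now apply Lemma~\ref{le:homog}, using $|\sqrt p-\sqrt q|^2\le|p-q|$. The squared distance from $\sqrt{\Phi_k}$ to the constant functions is at most $\epsilon/c+o(1)$, while its squared norm is at least $1-\epsilon-o(1)$. The same holds for~$\Phi_k'$. Both functions have positive mean, so
\begin{equation}\label{eq:overlap}
\liminf_k\int_{O_k}\sqrt{\Phi_k\Phi_k'}\,d\nu_k\;\ge\;1-\epsilon-2\epsilon/c\;>\;0\,.
\end{equation}

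On the other hand, unfolding bounds the integral in \eqref{eq:overlap} by a fixed finite linear combination of integrals
\[
\int_K\sqrt{\varphi_k(x)\,\varphi_k'(\gamma x)}\,d\lambda_k(x),\qquad K\subset U\cap\gamma^{-1}U\ \text{compact}.
\]
By Corollary~\ref{cor:periods} we may replace $\gamma x$ by~$x$, with an error tending to zero. By \eqref{eq:plaque} the result is at most ${\rm area}(D)^{-1}\int_W\sqrt{F_kF_k'}\,dm_k+o(1)=o(1)$. This contradicts~\eqref{eq:overlap}.
\end{proof}

\section{Applications to orbit closures and Hurwitz spaces}\label{sec:hurwitz}

\begin{Thm}\label{thm:closures}
For each triple $(\cH,A,B)$ there are $\varepsilon>0$ and a finite union $Z\subset\cH$ of proper orbit closures with the following properties.
\begin{itemize}
\item[(a)] Let $M\subset\cH$ be an orbit closure defined over~$\QQ$ and tangent to the deformations $\Rel_v$. If $M\not\subset Z$, then $M$ has gap~$\varepsilon$.
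\item[(b)] For each discrete~$x$, at most one component of $M_x$ does not lie over~$Z$.
\end{itemize}
\end{Thm}

\begin{proof}
Enumerate the proper orbit closures in~$\cH$, and let $Z_k$ be the union of the first~$k$. If a component of some $M_x$ does not lie over~$Z_k$, then its part over $Z_k$ has measure zero, by ergodicity. If (b) failed for every~$Z_k$, the uniform densities on two such components would contradict Theorem~\ref{thm:disjoint}.

Next suppose that, for every~$k$, some component of some $M_{x_k}$ does not lie over $Z_k$ and does not have gap~$1/k$. We obtain real functions $f_k$ on these components, of mean zero and norm one, with $\|hf_k-f_k\|_2\to0$ uniformly on compact sets. Subtract a median from~$f_k$. The positive or the negative part of the result has norm at least $1/\sqrt2$, and is supported on at most half of the component. Its normalized square $F_k$ is an admissible density, at $L^1$-distance at least one from the uniform density~$F_k^0$. The normalized positive and negative parts of $F_k-F_k^0$ are admissible and have disjoint supports. This again contradicts Theorem~\ref{thm:disjoint}. So for some~$k$, the choice $Z=Z_k$ and $\varepsilon=1/k$ satisfies~(b), and satisfies (a) for the images of the components of all~$M_x$.

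Now let $M$ be as in~(a). Discrete points are dense in~$M$, and the images of the components of $M_x$ through them lie in~$M$. We can choose a sequence of these images, none contained in~$Z$, that eventually leaves every proper orbit closure in~$M$. By \cite[Corollary~2.5]{EMM} their probability measures converge to that of~$M$. The inequality
\[
\sup_{\|h\|\le2}\|hf-f\|_2^2\;\ge\;\varepsilon^2\,{\rm Var}(f)
\]
passes to the limit for compactly supported continuous~$f$. By density it holds for all $f\in L^2(M)$.
\end{proof}

Let $\Pi$ be a ramification profile, that is, a list of $n$ non-trivial cycle types. As in \cite[Section~2.2]{CMZ}, the group $\SL$ acts on the space $\Omega_1H_d(\Pi)$ of coverings together with an area one differential pulled back from the torus. Its components correspond to those of $H_d(\Pi)$.

\begin{Thm}\label{thm:hurwitz}
Let $\Pi$ have $n\ge2$ branch points and genus $g\ge3$. There are $\varepsilon>0$, $C>0$ and a subset~$Z$ of the stratum, consisting of the hyperelliptic component (if any) and finitely many orbit closures of positive codimension, with the following property. For every~$d$, at most $C$ components of $\Omega_1H_d(\Pi)$ consist of primitive coverings and are not contained in~$Z$. Each of them has gap~$\varepsilon$.
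\end{Thm}

\begin{proof}
Label the ramification points. Let $A$ consist of those over the first branch point, and $B$ of all others. Let $Z$ be the union of the hyperelliptic component and the images of the sets from Theorem~\ref{thm:closures}.

A primitive covering is determined by its differential, since the torus is the quotient of the plane by the absolute periods. So a component of labeled primitive coverings is a subset of full measure in an orbit closure defined over~$\QQ$. Translating the last $n-1$ branch points by $v$ realizes $\Rel_v$. Theorem~\ref{thm:closures}\,(a) gives the gap, which is inherited by the unlabeled component.

To count the components, fix~$d$. Choose a pointed torus $(E,P_1,\dots,P_n)$ such that $P_2,\dots,P_n$ differ by torsion points, and such that none of its coverings in the components under consideration lies in~$Z$. This is possible because the first condition holds on a dense set and the second on a dense open set. The periods of these coverings are discrete. They lie in a single $\Gamma$-orbit. Indeed, $\Sp(2g,\ZZ)$ is transitive on the surjections $H_1\to H_1(E,\ZZ)$ of degree~$d$ (see \cite{Ka}), and each $c_j$ is determined modulo the absolute periods. This orbit splits into at most $[\Gamma:\Gamma(N)]$ orbits of~$\Gamma(N)$.

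Two of these coverings that lift to the same component of $M_x$ can be joined there by a path along which the branch points stay distinct. They therefore lie in the same component of the Hurwitz space. By Theorem~\ref{thm:closures}\,(b), each $\cH$ contributes at most $[\Gamma:\Gamma(N)]$ components.
\end{proof}

The components of $H_d(\Pi)$ correspond to the orbits of the pure mapping class group of the $n$-pointed torus on conjugacy classes of Hurwitz tuples. A fixed finite generating set turns each orbit into a graph.

\begin{Cor}\label{cor:expander}
The graphs of the components in Theorem~\ref{thm:hurwitz} form a family of expanders as $d$ varies. Their diameters are $O(\log d)$.
\end{Cor}

\begin{proof}
Let $V$ be such an orbit, and let $V'\subset V$ with $|V'|\le|V|/2$. Trivialize the covering $\Omega_1H_d(\Pi)\to\Omega_1\mathcal M_{1,n}$ over a fixed locally finite fundamental domain. Let $f$ be the indicator function of the sheets in~$V'$. Its variance is at least $|V'|/(2|V|)$.

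Fix a compact subset of the base with measure at least $1-\varepsilon^2/8$. Over this subset, the elements with $\|h\|\le2$ permute the sheets by finitely many mapping classes, independent of~$d$. Hence
\[
\|hf-f\|_2^2\;\le\;\frac{\varepsilon^2|V'|/4+C'\,|\partial V'|}{|V|}\,,
\]
where $\partial V'$ is the set of edges leaving~$V'$, and $C'$ is independent of~$d$. The gap now gives $|\partial V'|\ge\varepsilon^2|V'|/(4C')$. The number of coverings grows polynomially in~$d$ (\cite{EO}), which gives the bound on the diameter.
\end{proof}

\end{document}
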